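\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The nonfreeness of multiples of stably free modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

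\begin{abstract}
Let $P$ be a module over a commutative ring $R$ such that $P\oplus R^r\cong R^{m+r}$, where $m\ge r$. T.~Y.~Lam proved in 1976 that the direct sum of $r+1$ copies of $P$ is free. We show that his bound is optimal up to a polylogarithmic factor. Over any field and for all large $r$, there are such modules, of arbitrarily large rank, for which no sum of at most $r/(\log r)^3$ copies has even a free summand of rank $1$. The obstruction is a power of an Euler class in the motivic stable cohomotopy of a Stiefel variety. We detect it using a large elementary abelian group that acts on the cohomology of a truncated projective space.
\end{abstract}

\maketitle

\section{Introduction}

Let $m,r$ be positive integers. A module $P$ over a commutative ring $R$ is \emph{stably free of rank $m$ and type $r$} if
\[
P\oplus R^r\cong R^{m+r}.
\]
Such a module need not be free, but Bass's cancellation theorem \cite{Bass} implies that the multiple $P^{\oplus s}$ is free for large $s$. T.~Y.~Lam \cite{Lam} found a bound that does not involve the ring: $P^{\oplus s}$ is free whenever
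\begin{equation}\label{eq:Lam}
s\ge r+r/m.
\end{equation}
Write $\lambda(m,r)$ for the least $s\ge1$ such that $P^{\oplus s}$ is free for every $R$ and every such $P$. Thus $\lambda(m,r)\le r+1$ when $m\ge r$. Lam's theorem leaves the question of how many summands are really needed: how fast does $\lambda(m,r)$ grow with $r$, especially when the rank is large? The analogous question for real vector bundles was taken up by J.~Allard \cite{Allard}.

Over a field $k$ there is a universal example $P_{m,r}$, a module over the coordinate ring of the Stiefel variety $V_r(\A^{m+r})=\GL_{m+r}/\GL_m$. M.~Raynaud \cite{Raynaud} used Steenrod operations to show that it is usually not free, and her argument was carried over to motivic cohomology in \cite{Williams} and \cite{Primozic}. S.~Gant \cite{Gant}, following topological work of U.~Suter \cite{Suter}, proved that $P_{m,r}$ has no free summand of rank $1$ if $m,r\ge2$ and $m\not\equiv1\pmod{24}$. These results concern a single copy of the module. We know of no earlier lower bound for $\lambda(m,r)$ that holds in arbitrarily large rank and tends to infinity with $r$. We prove that the growth is nearly linear.

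\begin{IntroTheorem}[cf.\ Theorem \ref{thm:explicit} and Corollary \ref{cor:asymptotic}]\label{thm:A}
Let $k$ be a field and $r$ a sufficiently large integer. For all $m$ in an infinite arithmetic progression, and all $s\le r/(\log r)^3$, the module $P_{m,r}^{\oplus s}$ has no free summand of rank $1$. Consequently
\[
\frac{r}{(\log r)^3}<\limsup_{m\to\infty}\lambda(m,r)\le r+1 .
\]
\end{IntroTheorem}

The order of growth in Lam's theorem is therefore $r^{1-o(1)}$, and the exponent of $r$ in \eqref{eq:Lam} cannot be lowered. The examples are explicit. For instance, in characteristic other than $7$, the sum of $48$ copies of $P_{m,540}$ has no free summand of rank $1$ when $m$ is a large multiple of $49$. We do not determine $\lambda(m,r)$ exactly, nor whether the logarithmic factor can be removed. Our argument uses motivic weights in an essential way, so it makes no claim about topological vector bundles.

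The proof takes place in motivic stable homotopy theory. The universal module has an Euler class $e$ in stable cohomotopy, and a free summand of $P_{m,r}^{\oplus s}$ forces $e^s=0$. The comparison map from a truncated projective space to the Stiefel variety \cite{Williams,Gant} shows that $e$ is detected by an explicit extension $c$ of comodules over the dual Steenrod algebra. For large $m$, a count of weights shows that $e^s=0$ implies $c^s=0$ (Proposition \ref{prop:detect}). This is an elementary instance of the principle, developed in \cite{GWX}, that motivic homotopy in suitable weights is algebraic.

The main point is to show that $c^s\ne0$ for $s$ almost as large as $r$. The mod $p$ reduced powers are governed by the group of strict automorphisms of the additive formal group. Its group of $\F_p$-points is torsion free, but in weights below $p^p-1$ it cannot be distinguished from an elementary abelian quotient of rank $p-1$. We take $p$ of size about $\log r/\log\log r$ and find a subgroup of this quotient, of order $r^{1-o(1)}$, on which $c^s$ is nonzero (Proposition \ref{prop:nonzero}). Detecting $\Ext$ classes on a finite group of automorphisms of a formal group is an idea of Ravenel \cite{Ravenel}, who used a cyclic group of order $p$ at finite height.

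For completeness, we also show that the second term of \eqref{eq:Lam} is needed. This is much easier, and Raynaud's method suffices.

\begin{IntroTheorem}[cf.\ Theorem \ref{thm:fixed}]\label{thm:B}
For fixed $m\ge2$ we have $\lambda(m,r)\ge(1-o(1))\,r/m$ as $r\to\infty$. In each fixed rank $m\ge2$, Lam's bound is thus optimal up to a constant factor.
\end{IntroTheorem}

\subsection{Overview}
Sections \ref{sec:setup} and \ref{sec:stiefel} recall what we need about the Steenrod algebra and Stiefel varieties. Section \ref{sec:euler} introduces the Euler class and reduces the nonvanishing of its powers to algebra. The algebraic problem is solved in Section \ref{sec:group}. The two theorems are deduced in Section \ref{sec:main}.

\section{Setup}\label{sec:setup}

Until Section \ref{sec:main}, the field $k$ is algebraically closed and $p$ is an odd prime different from its characteristic. We work in the motivic stable homotopy category over $k$ and omit $\Sigma^\infty$ from the notation. The spectrum representing mod $p$ motivic cohomology is denoted $H$.

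An element of $\pi_{a,b}$ has \emph{weight} $b$ and \emph{Chow degree} $a-2b$. If $X$ is dualizable with dual $DX$, we identify $H^{a,b}(X)$ with $H_{-a,-b}(DX)$ and grade it accordingly. A class in $H^{a,b}(X)$ thus has weight $-b$ and Chow degree $2b-a$.

\subsection{The dual Steenrod algebra}
The coefficient ring of $H$ is $\M=\F_p[\tau]$, where $\tau\in H^{0,1}(\Spec k)$ \cite{VoevodskyBK}. By \cite[\S12]{VoevodskyRPO} and \cite[Theorem 1.1]{HKO}, the dual Steenrod algebra is
\[
\cA=H_{**}H=\M[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_0,\tau_1,\dots),
\]
and the $H$-module $H\wedge H$ is a wedge of suspensions of $H$ indexed by the monomials in the $\xi_i$ and $\tau_i$. The degrees are as follows.
\begin{equation}\label{eq:degrees}
\begin{array}{l|ccc}
 & \tau & \xi_i & \tau_i\\ \hline
\text{Chow degree} & 2 & 0 & 1\\
\text{weight} & -1 & p^i-1 & p^i-1
\end{array}
\end{equation}
The two units agree on $\tau$ for degree reasons, so $\cA$ is a Hopf algebra over $\M$. The homology of any spectrum is a left $\cA$-comodule, and the Hurewicz image of a homotopy class is primitive.

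The elements of positive Chow degree span a Hopf ideal. The quotient is
\[
\cQ=\F_p[\zeta_1,\zeta_2,\dots],\qquad \Delta(\zeta_j)=\sum_{i=0}^j\zeta_i\otimes\zeta_{j-i}^{p^i},
\]
where $\zeta_0=1$ and $\zeta_i$ is the conjugate of $\xi_i$. If $N$ is an $\cA$-comodule, then $N/\tau$ is a $\cQ$-comodule, and its coaction preserves Chow degree. On the hyperplane class $x\in H^{2,1}$ of a projective space, this coaction is
\begin{equation}\label{eq:coaction}
\psi(x)=\sum_{i\ge0}\zeta_i\otimes x^{p^i}.
\end{equation}

We abbreviate $\Ext^*_{\cA}(\M,N)$ to $\Ext^*_\cA(N)$, and similarly for $\cQ$. These groups are summed over all internal bidegrees, and we suppress shifts of bidegree in exact sequences. If $N$ is a comodule algebra that is free over $\M$, reduction of cobar complexes gives a ring homomorphism
\begin{equation}\label{eq:reduction}
\Ext^*_\cA(N)\to\Ext^*_\cQ(N/\tau).
\end{equation}

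\section{Stiefel varieties}\label{sec:stiefel}

We use the affine model of $V_r(\A^n)$, whose points are the pairs $(A,B)$ of $r\times n$ matrices with $AB^T=I_r$. Deleting the first rows defines a projection $V_{r+1}(\A^n)\to V_r(\A^n)$, and $V_n(\A^n)=\GL_n$.

From now on we put
\[
n=m+r,\qquad W=V_r(\A^n),\qquad W'=V_{r+1}(\A^n).
\]
The kernel of $A\colon\cO_W^n\to\cO_W^r$ is a vector bundle $E$ of rank $m$ with $E\oplus\cO_W^r\cong\cO_W^n$. Its module of sections is $P_{m,r}$. These definitions make sense over any field.

A point of $W'$ over $w\in W$ is a vector $b\in E_w$ together with a linear form on $E_w$ that takes the value $1$ on $b$. Hence $W'$ is a bundle of affine spaces over the complement $E\setminus0$ of the zero section, and there is a cofibre sequence
\begin{equation}\label{eq:cofibre}
W'_+\to W_+\xrightarrow{z}\Th(E).
\end{equation}
The stable trivialization of $E$ gives an equivalence of spectra
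\begin{equation}\label{eq:thom}
\Th(E)\simeq\Sigma^{2m,m}W_+.
\end{equation}
By \eqref{eq:cofibre}, \eqref{eq:thom} and induction on $r$, the suspension spectrum of every Stiefel variety is dualizable.

\subsection{Cohomology and the comparison map}
Let $\PP^{n-1}_{m}=\PP^{n-1}/\PP^{m-1}$ be the truncated projective space. Its reduced cohomology is the $\M$-submodule of $H^{**}(\PP^{n-1})$ with basis $x^m,\dots,x^{n-1}$. We use the following results of B.~Williams; see also \cite[\S5]{Gant} for the comparison map in this form.

\begin{proposition}[{\cite[Propositions 7 and 8, Theorems 18 and 19]{Williams}}]\label{prop:williams}
Let $1\le r\le n$.
\begin{enumerate}
\item The ring $H^{**}(V_r(\A^n))$ is the exterior algebra over $\M$ on classes $\alpha_i\in H^{2i-1,i}$, where $n-r<i\le n$.
\item The projections between Stiefel varieties, and the inclusions $\GL_n\to\GL_{n+1}$, pull $\alpha_i$ back to $\alpha_i$ whenever both classes are defined.
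\item There is a pointed map $\Sigma^{1,1}\PP^{n-1}_{n-r}\to V_r(\A^n)$ in the motivic homotopy category that pulls $\alpha_i$ back to a nonzero multiple of the suspension of $x^{i-1}$.
\end{enumerate}
\end{proposition}

The class $\alpha_i$ has Chow degree $1$ and weight $-i$. Let $M$ and $J$ be the parts of Chow degree $1$ in $H^{**}(W)/\tau$ and $H^{**}(W')/\tau$, respectively. They have bases $\alpha_{m+1},\dots,\alpha_n$ and $\alpha_m,\dots,\alpha_n$. There is an exact sequence of $\cQ$-comodules
\begin{equation}\label{eq:extension}
0\to M\to J\to\F_p\to0,
\end{equation}
whose class we denote by $c\in\Ext^1_\cQ(M)$. It is represented by the cocycle $\psi(\alpha_m)-1\otimes\alpha_m$, of weight $-m$. The comodule algebra $H^{**}(W)/\tau$ is the exterior algebra $\bigoplus_s\Lambda^sM$, so $c$ has powers $c^s\in\Ext^s_\cQ(\Lambda^sM)$.

Part (3) of the proposition, applied to $W'$, gives an isomorphism of $\cQ$-comodules
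\begin{equation}\label{eq:J}
J\cong J_{m,r}:=x^{m-1}\F_p[x]\big/x^{m+r}\F_p[x],
\end{equation}
where the coaction on the right is given by \eqref{eq:coaction}. It carries $M$ to the kernel of the linear form $\ell\colon J_{m,r}\to\F_p$ that takes the coefficient of $x^{m-1}$.

\section{The Euler class and its powers}\label{sec:euler}

Let $Y=D(W_+)$. The diagonal of $W$ makes $Y$ a commutative ring spectrum, and $N:=H_{**}Y$ is the ring $H^{**}(W)$. We define the \emph{Euler class} $e\in\pi_{-2m,-m}Y$ to be the composite
\[
W_+\xrightarrow{z}\Th(E)\simeq\Sigma^{2m,m}W_+\to S^{2m,m}.
\]
This is the motivic form of the stable cohomotopy Euler class of \cite[II, \S4]{CrabbJames}. The next lemma is the usual cup-length estimate for the genus of a fibration \cite{Schwarz}.

\begin{lemma}\label{lem:cover}
Suppose $W$ is covered by open subschemes $U_1,\dots,U_s$, over each of which $E$ has a nowhere-vanishing section. Then $e^s=0$.
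\end{lemma}
\begin{proof}
The inclusion $U_i\to W$ lifts to $E\setminus0$, so $z$ is null on $(U_i)_+$ and $e$ factors through $W/U_i$. Therefore $e^s$ factors through the diagonal map of pointed sheaves
\[
W_+\to W/U_1\wedge\dots\wedge W/U_s .
\]
This map is zero, since it is zero on each $U_i$.
\end{proof}

\subsection{The extension defined by the Euler class}
Let $C$ be the cofibre of $e\colon S^{-2m,-m}\to Y$.

\begin{lemma}\label{lem:gamma}
The sequence $0\to N\to H_{**}C\to\M\to0$ is exact. The homomorphism \eqref{eq:reduction} sends its class $\gamma\in\Ext^1_\cA(N)$ to a nonzero multiple of $c$.
\end{lemma}
\begin{proof}
Dualizing \eqref{eq:cofibre} and using \eqref{eq:thom} gives a cofibre sequence
\[
\Sigma^{-2m,-m}Y\to Y\to D(W'_+).
\]
The class $e$ is the composite of the first map with the suspended unit of $Y$. Hence there is a map $C\to D(W'_+)$ under $Y$. Since $N\to H^{**}(W')$ is injective by Proposition \ref{prop:williams}, we obtain a map of short exact sequences
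\[
\begin{array}{ccccccccc}
0&\to&N&\to&H_{**}C&\to&\M&\to&0\\
&&\|&&\downarrow&&\downarrow\\
0&\to&N&\to&H^{**}(W')&\to&N&\to&0 .
\end{array}
\]
The right vertical map is the unit, so the middle one is injective. Its image is generated by $N$ and a nonzero class in $H^{2m-1,m}(W')=\F_p\alpha_m$. Thus $\gamma$ is represented by a nonzero multiple of the cocycle $\psi(\alpha_m)-1\otimes\alpha_m$.
\end{proof}

\subsection{A weight argument}
The next proposition says that, for large $m$, no differential in the motivic Adams spectral sequence of $Y$ can hit $\gamma^s$. We argue directly with the Adams tower, and no convergence statement is needed.

\begin{proposition}\label{prop:detect}
Let $s\ge1$ and suppose that $m>(s-1)r$. If $e^s=0$, then $c^s=0$ in $\Ext^s_\cQ(\Lambda^sM)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:gamma}, it is enough to prove that $\gamma^s=0$. Let $I$ be the fibre of the unit $S^{0,0}\to H$, and put $Y_t=I^{\wedge t}\wedge Y$. There are cofibre sequences
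\begin{equation}\label{eq:tower}
Y_{t+1}\to Y_t\to H\wedge Y_t\to\Sigma^{1,0}Y_{t+1}.
\end{equation}
Write $\bar\cA=\cA/\M$. Both $H\wedge H$ and $H\wedge I$ are wedges of suspensions of $H$, so the K\"unneth formula gives
\[
N_t:=H_{**}(\Sigma^{t,0}Y_t)=\bar\cA^{\otimes t}\otimes_\M N.
\]
In homology, \eqref{eq:tower} induces the exact sequence of comodules
\begin{equation}\label{eq:ses}
0\to N_t\to\cA\otimes_\M N_t\to N_{t+1}\to0,
\end{equation}
which is the tensor product of $0\to\M\to\cA\to\bar\cA\to0$ with $N_t$. We write $\partial$ for the connecting homomorphisms of these sequences. Up to sign, each is multiplication by the class of $0\to\M\to\cA\to\bar\cA\to0$.

\smallskip
\textbf{Step 1: lifting $e^s$.} The Hurewicz image of $e$ is zero, so $e$ lifts to a class $\bar e\in\pi_{-2m,-m}Y_1$. Let $y\in\Ext^0_\cA(N_1)$ be the Hurewicz image of $\bar e$. The lift defines a map of cofibre sequences from $S^{-2m,-m}\to Y\to C$ to $Y_1\to Y\to H\wedge Y$, and this shows that $\partial y=\pm\gamma$.

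Smashing $s$ copies of $\bar e$ and multiplying in $Y$ gives a lift $\bar e^s\in\pi_{-2sm,-sm}Y_s$ of $e^s$. Its Hurewicz image is the product $y^s\in\Ext^0_\cA(N_s)$. By the description of $\partial$ above,
\begin{equation}\label{eq:gammas}
\partial^s(y^s)=\pm(\partial y)^s=\pm\gamma^s .
\end{equation}

\smallskip
\textbf{Step 2: a vanishing range.} We claim that
\[
\pi_{1-2sm,\,-sm}(H\wedge Y_t)=0\qquad\text{for }0\le t\le s-2.
\]
This group is the part of $N_t$ of weight $-sm$ and Chow degree $t+1\le s-1$. Consider a monomial in $N_t$ of this Chow degree. By \eqref{eq:degrees}, its only factors of negative weight are copies of $\tau$ and of the $\alpha_i$. Each such factor has positive Chow degree, and no factor has negative Chow degree, so there are at most $s-1$ of them. Each has weight at least $-n$. The weight of the monomial is therefore at least
\[
-(s-1)n=-sm+\bigl(m-(s-1)r\bigr)>-sm.
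\]
This proves the claim.

\smallskip
\textbf{Step 3: conclusion.} By Step 2 and \eqref{eq:tower}, the map $Y_{s-1}\to Y$ is injective on $\pi_{-2sm,-sm}$. If $e^s=0$, then $\bar e^s$ already maps to zero in $Y_{s-1}$, and so it is the boundary of a homotopy class of $H\wedge Y_{s-1}$. Taking Hurewicz images, we see that $y^s$ is the image of a primitive element of $\cA\otimes_\M N_{s-1}$ in \eqref{eq:ses}. Hence $\partial(y^s)=0$, and \eqref{eq:gammas} gives $\gamma^s=0$.
\end{proof}

\section{Detection by an elementary abelian group}\label{sec:group}

\subsection{A criterion in group cohomology}
Let $G$ be a group, and let $\ell\colon L\to\F_p$ be a surjection of $\F_p[G]$-modules onto the trivial module, with kernel $K$. We denote the class of this extension by $c(L)\in H^1(G;K)$. Its powers lie in $H^s(G;\Lambda^sK)$. The proof of the next lemma is the standard localization argument for elementary abelian groups, as in \cite{Quillen}.

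\begin{lemma}\label{lem:criterion}
Let $G$ be an elementary abelian $p$-group of order $q>1$. Suppose there is a linear form $\phi$ on $L$ such that
\begin{equation}\label{eq:norm}
\phi\Bigl(\sum_{g\in G}gv\Bigr)=\ell(v)\qquad\text{for all }v\in L.
\end{equation}
Then $c(L)^{q-1}\ne0$.
\end{lemma}
\begin{proof}
The map $L\to\F_p[G]$ given by $v\mapsto\sum_g\phi(g^{-1}v)\,g$ is equivariant. By \eqref{eq:norm}, its composite with the augmentation is $\ell$, so it carries $c(L)^{q-1}$ to $c(\F_p[G])^{q-1}$. We may therefore assume that $L=\F_p[G]$ and that $\ell$ is the augmentation.

For $j\ge1$, contraction with $\ell$ gives an exact sequence
\begin{equation}\label{eq:koszul}
0\to\Lambda^jK\to\Lambda^jL\to\Lambda^{j-1}K\to0.
\end{equation}
Exterior multiplication maps the tensor product of $0\to K\to L\to\F_p\to0$ with $\Lambda^{j-1}K$ to this sequence, and it is the identity on the last term. The connecting homomorphism of \eqref{eq:koszul} is therefore multiplication by $\pm c(L)$.

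Let $\theta\in H^*(G;\F_p)$ be the product of the Bocksteins of all nonzero elements of $H^1(G;\F_p)$. This class is not nilpotent, and it restricts to zero on every proper subgroup. The module $\Lambda^jL$ has a basis indexed, up to signs, by the $j$-element subsets of $G$. If $0<j<q$, the stabilizer of such a subset is a proper subgroup. It has odd order, so it fixes the corresponding basis vector. Hence $\Lambda^jL$ is a sum of permutation modules with proper stabilizers, and $\theta$ annihilates $H^*(G;\Lambda^jL)$ by Shapiro's lemma.

After inverting $\theta$, the connecting homomorphisms of \eqref{eq:koszul} thus become isomorphisms for $1\le j\le q-1$. Their composite sends the nonzero element $1\in H^*(G;\F_p)[\theta^{-1}]$ to $\pm c(L)^{q-1}$.
\end{proof}

\subsection{Additive automorphisms}
Let $\cO=\F_p[x]/(x^{p^p})$, and let $\Gamma$ be the group of automorphisms of $\cO$ of the form
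\[
g(x)=x+a_1x^p+\dots+a_{p-1}x^{p^{p-1}},\qquad a_i\in\F_p.
\]
Sending $g$ to $1+\sum a_iF^i$ identifies $\Gamma$ with the group of units of $\F_p[F]/(F^p)$ that have constant term $1$. The $p$-th power of such a unit is $1$, so $\Gamma$ is elementary abelian.

If two polynomials without constant term agree modulo $x^{p^p}$, then their $i$-th powers agree modulo $x^{i+p^p-1}$. Consequently, if $r<p^p-1$, substitution defines an action of $\Gamma$ on the space $J_{m,r}$ of \eqref{eq:J}, for every $m\ge1$. The form $\ell$ is invariant.

For the rest of this section, fix an integer $h\ge1$ with $2h+3\le p$, and put
\begin{equation}\label{eq:constants}
q=p^h,\qquad d=h(p-1)q,\qquad r_0=d-q+1.
\end{equation}
The bound on $h$ ensures that
\begin{equation}\label{eq:range}
qd<p^{2h+2}<p^p-1 .
\end{equation}
Let $G\subset\Gamma$ be generated by $1+F,\dots,1+F^h$. Consider an element $g=\prod_{i=1}^h(1+F^i)^{b_i}$ with $0\le b_i<p$. If $j$ is the least index with $b_j\ne0$, then $g\equiv1+b_jF^j$ modulo $F^{j+1}$, so $g(x)-x$ has $x$-adic order $p^j$. It follows that $G$ has order $q$, and that
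\begin{equation}\label{eq:different}
\sum_{g\in G,\ g\ne1}\operatorname{ord}\bigl(g(x)-x\bigr)=\sum_{j=1}^h(p-1)p^{h-j}\cdot p^j=d .
\end{equation}

The next lemma adapts the classical computation of traces by means of the different \cite[III, \S6]{Serre} to the truncated ring $\cO$.

\begin{lemma}\label{lem:trace}
If $q$ divides $m$, then the $G$-module $J_{m,r_0}$ has a linear form $\phi$ satisfying \eqref{eq:norm}.
\end{lemma}
\begin{proof}
The polynomial $t=\prod_{g\in G}g(x)$ lies in $x^q(1+x\F_p[x])$ and is $G$-invariant modulo $x^{q+p^p-1}$. Multiplication by $t$ is therefore an isomorphism of $G$-modules $J_{m,r_0}\to J_{m+q,r_0}$ that preserves $\ell$. So it is enough to treat one positive multiple of $q$. As $q$ divides $d$, we may take
\[
m=(q-1)d+q .
\]
Then $m+r_0=qd+1$. By \eqref{eq:range}, the module $J_{m,r_0}$ is the subquotient $x^{m-1}\cO/x^{qd+1}\cO$ of $\cO$.

For $g\in G$, define
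\[
\delta_g=\prod_{g'\in G,\ g'\ne g}\bigl(g(x)-g'(x)\bigr)\in\cO .
\]
We have $\delta_g=g(\delta_1)$, and this element has order $d$ by \eqref{eq:different}. Put
\[
w=\prod_{g\ne1}\delta_g,\qquad \delta=\prod_{g}\delta_g .
\]
These have orders $(q-1)d$ and $qd$, and $g(w)=\prod_{g'\ne g}\delta_{g'}$. The element $v_j=x^{q-1+j}w$ has order $m-1+j$ for $0\le j\le r_0$. Hence $v_0,\dots,v_{r_0}$ is a basis of $J_{m,r_0}$, and $\ell(v_j)$ is nonzero only for $j=0$.

Let $\sigma_j$ be the complete symmetric polynomial of degree $j$. Recall Euler's identity
\[
\sum_{i=1}^q\frac{y_i^{\,q-1+j}}{\prod_{i'\ne i}(y_i-y_{i'})}=\sigma_j(y_1,\dots,y_q)\qquad(j\ge0).
\]
Multiplying by the product of all $q$ denominators gives an identity of polynomials with integer coefficients. Substituting the elements $g(x)$ for the variables, we obtain
\[
\sum_{g\in G}g(v_j)=\delta\cdot\sigma_j\bigl(g(x):g\in G\bigr)
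\]
in $\cO$. For $j=0$ the right side has order exactly $qd$, and for $j\ge1$ it is divisible by $x^{qd+1}$. A suitable multiple of the coefficient of $x^{qd}$ is thus the required form $\phi$.
\end{proof}

\subsection{Nonvanishing over the Steenrod algebra}

\begin{proposition}\label{prop:nonzero}
If $r=r_0$ and $q$ divides $m$, then $c^{q-1}\ne0$ in $\Ext^{q-1}_\cQ(\Lambda^{q-1}M)$.
\end{proposition}
\begin{proof}
Put $s=q-1$, and let $\cQ'=\F_p[\zeta_1,\dots,\zeta_{p-1}]$. This is a sub-Hopf algebra of $\cQ$, and it contains every element of weight less than $p^p-1$. The weights in $J$ differ by at most $r_0<p^p-1$, so \eqref{eq:extension} is a sequence of $\cQ'$-comodules. Let $c'\in\Ext^1_{\cQ'}(M)$ be its class. It maps to $c$.

The class $c^s$ has weight $-sm$. Every homogeneous element of $\Lambda^sM$ has weight at least $-sn$. Thus, in a monomial of $\cQ^{\otimes t}\otimes\Lambda^sM$ of weight $-sm$, the factors from $\cQ$ have total weight at most
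\[
sr_0<qd<p^p-1,
\]
by \eqref{eq:range}. The cobar complexes of $\Lambda^sM$ over $\cQ'$ and over $\cQ$ therefore coincide in weight $-sm$. It suffices to prove that $(c')^s\ne0$.

The formula for $\Delta(\zeta_j)$ shows that the group of $\F_p$-points of $\Spec\cQ'$ is $\Gamma$. By \eqref{eq:coaction} and \eqref{eq:J}, the resulting action on $J\cong J_{m,r_0}$ is the substitution action. Evaluation at the elements of $G$ maps the cobar complex to the complex of group cochains, compatibly with products. It sends $(c')^s$ to a nonzero scalar times
\[
c(J_{m,r_0})^s\in H^s(G;\Lambda^sM).
\]
This class is nonzero by Lemmas \ref{lem:criterion} and \ref{lem:trace}.
\end{proof}

\section{The nonfreeness of multiples}\label{sec:main}

In this section $k$ is an arbitrary field. Both theorems below assert that something does not exist, and its existence would persist under extension of the field. In their proofs we may therefore continue to assume that $k$ is algebraically closed.

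\subsection{The case of large rank}

\begin{theorem}\label{thm:explicit}
Let $p$ be a prime different from the characteristic of $k$, and let $h\ge1$ satisfy $2h+3\le p$. Put
\[
q=p^h,\qquad r_0=(hp-h-1)q+1 .
\]
Suppose that $r\ge r_0$, and that $m$ is a multiple of $q$ with $m>(q-2)r_0$. Then $V_r(\A^{m+r})$ cannot be covered by fewer than $q$ open subschemes over each of which $E$ has a nowhere-vanishing section. In particular, $P_{m,r}^{\oplus s}$ has no free summand of rank $1$ for any $s<q$.
\end{theorem}
\begin{proof}
The integer $r_0$ is that of \eqref{eq:constants}. Taking block sums with an identity matrix defines a map $V_{r_0}(\A^{m+r_0})\to V_r(\A^{m+r})$ that pulls $E$ back to $E$. We may therefore assume $r=r_0$. A cover as in the statement would give $e^{q-1}=0$ by Lemma \ref{lem:cover}. Proposition \ref{prop:detect} would then give $c^{q-1}=0$, contradicting Proposition \ref{prop:nonzero}.

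A generator $(v_1,\dots,v_s)$ of a free summand of rank $1$ in $P_{m,r}^{\oplus s}$ is a nowhere-vanishing section of $E^{\oplus s}$. The $s$ open subschemes $\{v_i\ne0\}$ then cover the Stiefel variety, so $s\ge q$.
\end{proof}

The example in the introduction is the case $p=7$, $h=2$. Together with Lam's bound, the next corollary proves Theorem \ref{thm:A}.

\begin{corollary}\label{cor:asymptotic}
For every sufficiently large $r$ there is an integer $q>r/(\log r)^3$ with the following property. If $m$ is a multiple of $q$ with $m\ge qr$, then $P_{m,r}^{\oplus s}$ has no free summand of rank $1$ for any $s<q$.
\end{corollary}
\begin{proof}
Put $u=\log r/\log\log r$. By Bertrand's postulate there are at least two primes in the interval $(3u,12u]$. Choose one of them, $p$, different from the characteristic of $k$. Let $h$ be the largest integer with $hp^{h+1}\le r$, and put $q=p^h$. For large $r$ we have $h\ge1$ and
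\[
h\le\frac{\log r}{\log p}\le\frac{\log r}{\log u}=(1+o(1))\,u,
\]
so that $2h+3\le p$. Moreover $r_0\le hp^{h+1}\le r$, and Theorem \ref{thm:explicit} applies. The maximality of $h$ gives $r<(h+1)p^{h+2}\le p^3q$. Hence
\[
q>\frac{r}{(12u)^3}\ge\frac{r}{(\log r)^3}
\]
for large $r$.
\end{proof}

\begin{remark}
The estimate is better for special values of $r$. Take $p=2h+3$ and $r=r_0$, and let $p\to\infty$. Then $r/q\le hp\sim p^2/2$ and $p\sim2\log r/\log\log r$. Thus, for infinitely many $r$,
\[
\limsup_{m\to\infty}\lambda(m,r)\ge\Bigl(\frac12-o(1)\Bigr)\,r\Bigl(\frac{\log\log r}{\log r}\Bigr)^2 .
\]
\end{remark}

\subsection{The case of fixed rank}
In small rank a single Steenrod operation suffices, as in \cite{Raynaud}.

\begin{theorem}\label{thm:fixed}
Let $m\ge2$ and $s\ge1$. Suppose there is an odd prime $p$, different from the characteristic of $k$, such that $sm\le p<m+r$. Then $P_{m,r}^{\oplus s}$ is not free.
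\end{theorem}
\begin{proof}
Let $\mu\colon W\to V_{sr}(\A^{sn})$ be the block sum $(A,B)\mapsto(A^{\oplus s},B^{\oplus s})$. Since $sm<p+1\le n$, the class $\alpha_{p+1}$ is defined on both the source and the target. We claim that
\[
\mu^*\alpha_{p+1}=s\,\alpha_{p+1}.
\]
The part of Chow degree $1$ in $H^{**}(\GL_{sn}\times\GL_{sn})$ is spanned by the classes $\alpha_i\otimes1$ and $1\otimes\alpha_i$. Hence the pullback of $\alpha_i$ is additive for pointwise products of maps to $\GL_{sn}$, and it is zero for constant maps. The composite of $\mu$ with $\GL_n\to W$ is the projection of a map $\GL_n\to\GL_{sn}$ which is a product of $s$ copies of the standard inclusion and some constant permutation matrices. The claim follows from Proposition \ref{prop:williams}(2), since $H^{**}(W)\to H^{**}(\GL_n)$ is injective.

Suppose $P_{m,r}^{\oplus s}$ is free. A basis of it, together with the columns of $(B^{\oplus s})^T$, is a basis of $\cO_W^{sn}$. This provides a lift $\tilde\mu\colon W\to\GL_{sn}$ of $\mu$. The reduced power $\mathcal P^1$ preserves Chow degree and sends $x$ to $x^p$. By Proposition \ref{prop:williams}(3), the class $\mathcal P^1\alpha_2$ on $\GL_{sn}$ is therefore a nonzero multiple of $\alpha_{p+1}$. But $\tilde\mu^*\alpha_2$ lies in $H^{3,2}(W)$, which is zero because $m\ge2$. We conclude that $s\,\alpha_{p+1}=0$ in $H^{**}(W)$. This is impossible, as $0<s<p$.
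\end{proof}

Now take $k=\mathbb C$, and let $p$ be the largest prime less than $m+r$. Theorem \ref{thm:fixed} gives $\lambda(m,r)>p/m$ for large $r$, and $p\sim r$ by the prime number theorem. This proves Theorem \ref{thm:B}.

\end{document}
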